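\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title{H\"older gradient estimates for singular or degenerate equations with bounded ellipticity ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove, in every dimension, an interior $C^{1,\alpha}$ estimate for weak solutions of
\[
\diver A(\nabla u)=0
\]
under the sole assumption that the ellipticity ratio of $A$ is bounded. The field $A$ need not be a gradient, and nothing is assumed about the set where the equation is singular or degenerate. The exponent and the constant depend only on the dimension and on the ratio. In particular, minimizers of quasiuniformly convex integrands are $C^{1,\alpha}$.
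\end{abstract}

\section{Introduction}

Let $n\ge2$, $\delta\in(0,1]$, and let $A:\R^n\to\R^n$ be a continuous nonconstant field with
\begin{equation}\label{eq:mono}
(A(p)-A(q))\cdot(p-q)\ge\delta\,|A(p)-A(q)|\,|p-q|\quad\text{for all }p,q\in\R^n.
\end{equation}
This paper concerns the interior regularity theory of
\begin{equation}\label{eq:main}
\diver A(\nabla u)=0.
\end{equation}
Fields satisfying \eqref{eq:mono} are called $\delta$-monotone \cite{Kov}. The condition expresses, without derivatives, that the ellipticity ratio is bounded. For instance, it holds if $A\in W^{1,1}_{loc}$ and
\[
DA(p)\xi\cdot\xi\ge\delta\,a(p)|\xi|^2,\qquad |DA(p)|\le a(p)\quad\text{for a.e. }p,
\]
whatever the function $a\ge0$ is.

When $a$ lies between two positive constants, the $C^{1,\alpha}$ regularity of solutions is the theorem of De Giorgi \cite{DG} and Nash \cite{Nash}. When $a(p)$ is a power of $|p|$, the equation is of $p$-Laplacian type, and the result is due to Ural'tseva \cite{Ur}, Uhlenbeck \cite{Uh}, DiBenedetto \cite{DB} and Tolksdorf \cite{To}, among others. Lieberman \cite{Li} allowed general radial functions $a$ of Orlicz type. In all these cases the equation can degenerate at only one value of the gradient.

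When $n=2$, the function $a$ plays no role, because of the estimates of Morrey and Nirenberg for non-divergence equations (see \cite[Chapter 12]{GT}). These estimates fail in higher dimensions. For example, $(x_1^2+x_2^2-x_3^2-x_4^2)/|x|$ solves a uniformly elliptic non-divergence equation in $\R^4$, see \cite{HNY}.

When $n\ge3$ and $a$ is arbitrary, the closest results concern the variational case $A=\nabla F$. Here $F$ is \emph{quasiuniformly convex} in the sense of Kovalev-Maldonado \cite{KM}: it is convex, not affine, of class $C^1\cap W^{2,1}_{loc}$, and $\lambda_{\max}(D^2F)\le H\lambda_{\min}(D^2F)$ a.e. for some constant $H$. Guarnotta-Mosconi \cite{GM} proved that $\nabla F(\nabla u)\in W^{1,2}_{loc}$ for minimizers $u$, and Marino-Mosconi \cite{MM} proved that minimizers are locally Lipschitz. As far as we know, the continuity of the gradient has remained open, as has the Lipschitz estimate when $A$ is not a gradient.

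A related line of work drops the bound on the ratio and restricts instead the dimension or the degeneracy set. See De Silva-Savin \cite{DS}, Lacombe-Lamy \cite{LL} and Lamy-Tione \cite{LT} for the plane, Colombo-Figalli \cite{CF} for a convex degeneracy set, and Mooney \cite{Mo} for a finite one contained in a two-dimensional plane. Mooney also found a Lipschitz minimizer of a strictly convex functional in $\R^4$ that is not $C^1$. Thus \eqref{eq:mono} cannot be replaced by strict monotonicity.

By a weak solution of \eqref{eq:main} we mean a distributional solution $u\in W^{1,1}_{loc}$ with $|A(\nabla u)||\nabla u|\in L^1_{loc}$. We write $B_r(x)$ for the open ball of radius $r$ about $x$, and $B_r=B_r(0)$.

\begin{theorem}\label{thm:main}
Let $A$ be continuous, nonconstant and satisfy \eqref{eq:mono}, and let $u$ be a weak solution of \eqref{eq:main} in $B_1\subset\R^n$. Then $u\in C^{1,\alpha}_{loc}(B_1)$ and
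\[
\|\nabla u\|_{C^\alpha(B_{1/2})}\le C\|u\|_{L^1(B_1)},
\]
where $\alpha\in(0,1)$ and $C>0$ depend only on $n$ and $\delta$.
\end{theorem}

\begin{corollary}\label{cor:min}
If $F$ is quasiuniformly convex with constant $H$, then every local minimizer $u\in W^{1,1}_{loc}$ of $\int F(\nabla u)$, with $F(\nabla u)\in L^1_{loc}$, belongs to $C^{1,\alpha}_{loc}$ for some $\alpha=\alpha(n,H)>0$.
\end{corollary}

By scaling, entire solutions of \eqref{eq:main} that grow like $o(|x|^{1+\alpha})$ are affine. Since \eqref{eq:mono} is preserved by sums and translations, Theorem \ref{thm:main} applies for example to
\[
A(p)=\sum_{i=1}^\infty \frac{2^{-i}}{1+|p_i|}\,|p-p_i|^{-1/2}(p-p_i),\qquad \{p_i\}\text{ dense in }\R^n,
\]
whose derivative is unbounded on every open set.

Our proof is built on the alternative used by Jin-Silvestre \cite{JS} and Imbert-Jin-Silvestre \cite{IJS} for parabolic $p$-Laplacian equations. Either the upper bound for a projection $\nabla u\cdot e$ improves in a smaller ball, or $u$ is close to an affine function. Related arguments appear in \cite{DB,DS,CF}. In \cite{IJS} the first case rests on the weak Harnack inequality for the differentiated equation, and the second on a small perturbation theorem \cite{Sa,Wa}. Both require the equation to be nondegenerate near the relevant value of the gradient. Here there may be no such value.

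In the second case a Lipschitz estimate will suffice, because our class of equations is invariant under subtraction of affine functions. The main difficulty is in the first case. We do not try to treat every direction $e$, and we select one by a counting argument. Suppose that $\nabla u$ takes values in a convex set $K$. Consider a cap of $K$ with normal $e$, whose diameter is about $R$ times its depth, and suppose that $\nabla u$ enters this cap in the smaller ball.

Using finite differences, we find a segment of length at least $c(\log 2R)^{-C}$ along which $u$ has almost the largest slope allowed by $K$ (Lemma \ref{lem:segment}). This already gives the Lipschitz estimate. Next we widen the segment to a strip (Lemma \ref{lem:strip}). It follows that the measure of the set where $\nabla u$ lies in a slightly deeper cap exceeds the measure of the set of approximate normals of the cap, by a positive power of $R$ (Lemma \ref{lem:mass}). On the other hand, there is always a direction for which the first measure is at most a constant times the second (Lemma \ref{lem:select}). For that direction $R$ is bounded. Then $u$ is almost monotone in a cone of directions, and the Harnack inequality shows that it is close to an affine function.

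Some of these steps adapt known ideas. Trapping a function between two cones near a segment of maximal slope is familiar from the infinity Laplacian \cite{CE}. Cones of monotonicity are combined with the Harnack inequality in \cite{Ca}. The proof of Lemma \ref{lem:select} is modeled on the cap covering technique of \cite{ELR,BL}.

In Sections \ref{sec:prelim}, \ref{sec:lip} and \ref{sec:holder} we work with smooth fields and classical solutions. The smoothness is removed in Section \ref{sec:approx}, and the selection of the direction is proved in the appendix. Constants that depend only on $n$ and $\delta$ are called universal. Unless otherwise stated, $c$ and $C$ are positive universal constants.

\section{Preliminary estimates}\label{sec:prelim}

Kovalev \cite{Kov} proved that a nonconstant $\delta$-monotone map of $\R^n$, $n\ge2$, is quasisymmetric, with a distortion function depending only on $\delta$. In particular $A$ is injective, and $|A(q)-A(p)|\le C|A(q')-A(p)|$ whenever $|q-p|\le2|q'-p|$. By iteration, there is a universal $b\ge1$ such that
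\begin{equation}\label{eq:qs}
|A(q)-A(p)|\le Ct^b|A(q')-A(p)|\quad\text{if }|q-p|\le t|q'-p|\text{ and }t\ge1.
\end{equation}
We denote
\[
\omega(p)=\max_{|q-p|=1}|A(q)-A(p)|>0,\qquad \E(p,q)=|A(p)-A(q)|\,|p-q|.
\]

\begin{lemma}\label{lem:qs}
For all $p,q,p_0,\dots,p_m\in\R^n$ and $\theta\in(0,1]$,
\begin{align}
|A(q)-A(p)|+\omega(q)&\le C(1+|p-q|)^b\,\omega(p),\label{eq:w1}\\
\omega(p)|p-q|&\le\theta\,\omega(p)+C\theta^{-b}\E(p,q),\label{eq:w2}\\
\E(p_0,p_m)&\le Cm^{b+1}\sum_{i=1}^m\E(p_{i-1},p_i).\label{eq:w3}
\end{align}
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:qs} and the triangle inequality. The second is trivial if $|p-q|\le\theta$, and otherwise \eqref{eq:qs} gives $\omega(p)\le C\theta^{-b}|A(p)-A(q)|$. For the third, choose $i$ that maximizes $|p_i-p_{i-1}|$. Any two of the points are at distance at most $m|p_i-p_{i-1}|$. Hence $|A(p_j)-A(p_i)|\le Cm^b|A(p_{i-1})-A(p_i)|$ for $j=0$ and $j=m$, and so $\E(p_0,p_m)\le Cm^{b+1}\E(p_{i-1},p_i)$.
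\end{proof}

We call $u$ a \emph{regular solution} if it is a $C^2$ solution of \eqref{eq:main} for some smooth $\delta$-monotone field $A$ with $DA\neq0$ everywhere. In that case, for $\beta\ne0$, $r>0$, $q\in\R^n$ and $k\in\R$, the function
\[
\beta u(x_0+rx)+q\cdot x+k
\]
is again a regular solution, for the field $\beta A((p-q)/(\beta r))$ and with the same $\delta$. We can also multiply $A$ by a positive constant.

For a smooth field, \eqref{eq:mono} and \eqref{eq:qs} give $DA\,\xi\cdot\xi\ge\delta|DA\,\xi||\xi|\ge c|DA||\xi|^2$. Dividing the equation by $|DA(\nabla u)|$, we see that a regular solution solves a linear non-divergence equation with universal ellipticity constants. The Krylov-Safonov theory \cite[Theorem 9.20, Corollary 9.25]{GT} therefore gives, for a regular solution in $B_1$,
\begin{equation}\label{eq:KS}
\sup_{B_{3/4}}|u|\le C\|u\|_{L^1(B_1)},\qquad\text{and}\qquad \sup_{B_{3/4}}u\le C\inf_{B_{3/4}}u\quad\text{if }u\ge0.
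\end{equation}

The divergence structure enters the a priori estimates only through the next lemma.

\begin{lemma}\label{lem:cacc}
Let $u$ be a regular solution, $y\in\R^n$ and $k\in\R$. Assume that $\phi=u(\cdot+y)-u+k$ is defined and satisfies $\phi\le m$ in $B_{r+\mu}$, where $0<m\le4\mu$. Then
\[
\int_{B_r\cap\{\phi>0\}}\E\big(\nabla u(x),\nabla u(x+y)\big)\,dx\le C\,\frac m\mu\int_{B_{r+\mu}\cap\{\phi>0\}}\omega(\nabla u)\,dx.
\]
\end{lemma}

\begin{proof}
The field $V=A(\nabla u(\cdot+y))-A(\nabla u)$ is divergence free, and $V\cdot\nabla\phi\ge\delta|V||\nabla\phi|$. Take $\eta\in C_c^\infty(B_{r+\mu})$ with $0\le\eta\le1$, $\eta=1$ in $B_r$ and $|\nabla\eta|\le2/\mu$. Testing with $\eta^{b+1}\phi^+$, we get
\[
\delta\int_{\{\phi>0\}}\eta^{b+1}|V||\nabla\phi|\le\frac{2(b+1)m}{\mu}\int_{\{\phi>0\}}\eta^b|V|.
\]
The contribution to the right hand side of the set where $\delta\eta|\nabla\phi|\ge16(b+1)$ is at most half of the left hand side. Outside this set, \eqref{eq:w1} gives $\eta^b|V|\le C(\eta+\eta|\nabla\phi|)^b\omega(\nabla u)\le C\omega(\nabla u)$.
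\end{proof}

\section{Lipschitz estimates}\label{sec:lip}

We obtain the Lipschitz estimate from a statement about segments of almost maximal slope, which will be used again in Section \ref{sec:holder}. Let $u$ be a regular solution in $B_4$, with $A$ normalized by $\omega(0)=1$. Let $e\in\mathbb S^{n-1}$ and $R\ge1$, and assume that
\begin{align}
&\nabla u\cdot v\le1\quad\text{in }B_4\quad\text{whenever }|v-e|\le1/R,\label{eq:H1}\\
&\nabla u\cdot e>-1\quad\text{at some point of }B_1.\label{eq:H2}
\end{align}
For $\lambda\in[1,3]$ let $\V_\lambda=\{v:|v-e|\le\lambda/(6R)\}$. For $v\in\V_3$ and $0<t\le1/4$, define the open sets
\[
S_\lambda(v,t)=\{x\in B_\lambda: u(x+tv)-u(x)>-\lambda t\},\qquad S^*_\lambda(v,t)=\bigcup_{0<s\le t}S_\lambda(v,s).
\]
Given a length $h\in(0,1/4]$, to be chosen later, we set
\[
Y(\lambda)=\sup_{v\in\V_\lambda}\int_{S_\lambda^*(v,h)}\omega(\nabla u)\,dx.
\]
This function is nondecreasing, and $Y(1)>0$ by \eqref{eq:H2}. By \eqref{eq:H1} we have $u(x+tv)-u(x)+\lambda t\le4t$ in $B_3$. Thus Lemma \ref{lem:cacc} gives
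\begin{equation}\label{eq:energy}
\int_{S_\lambda(v,t)}\E\big(\nabla u(x),\nabla u(x+tv)\big)\,dx\le C\,\frac t\mu\,Y(\lambda+\mu)
\end{equation}
whenever $\lambda+\mu\le3$, $v\in\V_\lambda$ and $0<t\le\min(h,\mu)$.

We first show that most short segments can be prolonged with a small loss of slope. Let $\gamma=1/(1+b)$.

\begin{lemma}\label{lem:prolong}
Assume \eqref{eq:H1}. Let $1\le\lambda<\lambda+2\mu\le3$, $v\in\V_\lambda$ and $0<\ell\le\min(h,\mu)$. Then, for a universal $C_0\ge1$,
\[
\int_{S^*_\lambda(v,\ell)\setminus S_{\lambda+\mu}(v,\ell)}\omega(\nabla u)\,dx\le\frac{C_0}{\mu}\Big(\frac\ell\mu\Big)^\gamma Y(\lambda+2\mu).
\]
\end{lemma}

\begin{proof}
For $x\in B_\lambda$ let $f(t)=u(x+tv)-u(x)+(\lambda+\mu)t$, so that $f(t)>0$ if and only if $x\in S_{\lambda+\mu}(v,t)$. Define
\[
I(x)=\int_{(0,\ell)\cap\{f>0\}}|f'(t)-f'(0)|\,\frac{dt}t.
\]
We use \eqref{eq:w2} with $\theta=(t/\mu)^\gamma$, and then \eqref{eq:energy}, to obtain
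\begin{align*}
\int_{B_\lambda}\omega(\nabla u)\,I\,dx&\le2\int_0^\ell\int_{S_{\lambda+\mu}(v,t)}\omega(\nabla u(x))\,|\nabla u(x+tv)-\nabla u(x)|\,dx\,\frac{dt}t\\
&\le C\,Y(\lambda+2\mu)\int_0^\ell\Big(\frac t\mu\Big)^\gamma\frac{dt}t\le C\Big(\frac\ell\mu\Big)^\gamma Y(\lambda+2\mu).
\end{align*}
It remains to show that $I(x)>\mu/2$ for $x\in S^*_\lambda(v,\ell)\setminus S_{\lambda+\mu}(v,\ell)$.

For such $x$ we have $f(0)=0$, $f(\ell)\le0$, and $f(t_0)>\mu t_0$ for some $t_0\in(0,\ell)$. Let $(t_1,t_2)\subset(0,\ell)$ be the component of $\{f>0\}$ containing $t_0$, so that $f(t_1)=f(t_2)=0$. Suppose that $I(x)\le\mu/2$. Then
\[
\mu t_0<f(t_0)\le f'(0)(t_0-t_1)+\mu t_0/2,
\]
which forces $f'(0)>\mu/2$. Consequently
\[
f(t_2)\ge f(t_0)+f'(0)(t_2-t_0)-\mu t_2/2>\mu t_0/2>0,
\]
a contradiction.
\end{proof}

To compare the weight $\omega(\nabla u)$ with Lebesgue measure, we assume for the moment that
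\begin{equation}\label{eq:H3}
|\nabla u|\le C_1R\ \text{ in }B_{t/(8R)}(x)\cup B_{t/(8R)}(x+tv)\quad\text{if }v\in\V_3,\ t\le\tfrac14,\ x\in S_3(v,t).
\end{equation}
Corollary \ref{cor:H3} will show that this holds automatically.

\begin{lemma}[Long segments]\label{lem:segment}
Assume \eqref{eq:H1}, \eqref{eq:H2} and \eqref{eq:H3}. Then there exist $h,\mu$ with
\[
c(\log2R)^{-C}\le h\le\mu\le1/4,
\]
a number $\lambda\in[2,3-4\mu]$ and a vector $v\in\V_\lambda$ such that
\begin{equation}\label{eq:doubling}
0<Y(\lambda+4\mu)\le8\int_{S_{\lambda+\mu}(v,h)}\omega(\nabla u)\,dx.
\end{equation}
In particular $S_3(v,h)\ne\emptyset$. In this lemma and its proof, $c$ and $C$ depend only on $n,\delta$ and $C_1$.
\end{lemma}

\begin{proof}
By \eqref{eq:H3} and \eqref{eq:w1}, we have $cR^{-b}\le\omega(\nabla u)\le CR^b$ on all the sets $S_\lambda(v,t)$. Hence $Y(3)\le CR^b$. We claim that, for any choice of $h$,
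\begin{equation}\label{eq:lower}
Y(2)\ge c(h/R)^C.
\end{equation}

Let $1\le\lambda<\lambda+2\mu\le3$, $v\in\V_\lambda$ and $t\le h$. If $x\in S_{\lambda+\mu}(v,t)$, then \eqref{eq:H3} shows that $B_{c\mu t/R}(x)\subset S_{\lambda+2\mu}(v,t)$, so that $Y(\lambda+2\mu)\ge cR^{-b}(\mu t/R)^n$. Therefore $S_{\lambda+\mu}(v,t)$ is empty for $\ell\le t\le h$, where
\[
\ell=C\mu^{-1}R^{1+b/n}\,Y(\lambda+2\mu)^{1/n}.
\]
If $\ell\le\min(h,\mu)$, then $S^*_\lambda(v,h)=S^*_\lambda(v,\ell)\setminus S_{\lambda+\mu}(v,\ell)$ and Lemma \ref{lem:prolong} applies. Otherwise $\ell\ge h\mu$, and we just use that $Y$ is monotone. In both cases
\[
Y(\lambda)\le\frac{C_0}\mu\Big(\frac{\ell}{h\mu}\Big)^\gamma Y(\lambda+2\mu)\le C\Big(\frac R{h\mu}\Big)^CY(\lambda+2\mu)^{1+\gamma/n}.
\]
Thus $Y_i=Y(1+2^{-i})$ satisfies $Y_{i+1}\le C(R/h)^C2^{Ci}Y_i^{1+\gamma/n}$. If \eqref{eq:lower} failed for suitable constants, De Giorgi's iteration lemma would give $Y_i\to0$. This is impossible since $Y(1)>0$, and the claim is proved.

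Now, for a positive integer $m$, choose
\[
\mu=\frac1{4m},\qquad h=\mu\Big(\frac\mu{4C_0}\Big)^{1/\gamma}.
\]
Then $Y(3)/Y(2)\le C(Rm)^C$. This is at most $2^m$ if $m=\lceil C_*\log2R\rceil$ with $C_*$ large. Dividing $[2,3]$ into $m$ equal intervals, we find $\lambda\in[2,3-4\mu]$ with $Y(\lambda+4\mu)\le2Y(\lambda)$. Pick $v\in\V_\lambda$ such that the integral of $\omega(\nabla u)$ over $S_\lambda^*(v,h)$ is at least $\frac34Y(\lambda)$. Lemma \ref{lem:prolong} with $\ell=h$ yields
\[
\int_{S_{\lambda+\mu}(v,h)}\omega(\nabla u)\,dx\ge\tfrac34Y(\lambda)-\tfrac14Y(\lambda+2\mu)\ge\tfrac14Y(\lambda)\ge\tfrac18Y(\lambda+4\mu).\qedhere
\]
\end{proof}

\begin{theorem}[Lipschitz estimate]\label{thm:lip}
If $u$ is a regular solution in $B_1$, then
\[
\sup_{B_{1/2}}|\nabla u|\le C\osc_{B_1}u.
\]
\end{theorem}

\begin{proof}
Let $x_0$ maximize $(3/4-|x|)|\nabla u(x)|$ over $\overline B_{3/4}$. We may assume that the maximum is positive. Let $r=(3/4-|x_0|)/80$, $M=\frac{20}{19}|\nabla u(x_0)|$ and $e=\nabla u(x_0)/|\nabla u(x_0)|$. Then $|\nabla u|\le M$ in $B_{4r}(x_0)$. The function
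\[
\tilde u(x)=\frac{10}{Mr}\,u(x_0+rx)-10\,e\cdot x
\]
satisfies $|\nabla\tilde u|\le20$ and $\nabla\tilde u\cdot e\le0$ in $B_4$, and $\nabla\tilde u(0)\cdot e=-1/2$. So \eqref{eq:H1}, \eqref{eq:H2} and \eqref{eq:H3} hold for $\tilde u$ with $R=20$ and $C_1=1$. By Lemma \ref{lem:segment}, $\tilde u(x+hv)-\tilde u(x)>-3h$ for some $x\in B_3$, $v\in\V_3$ and $h\in[c,1/4]$. Hence
\[
\frac{10}{Mr}\osc_{B_1}u\ge(10\,e\cdot v-3)h\ge6h.
\]
This gives $Mr\le C\osc_{B_1}u$, and the conclusion follows from the choice of $x_0$.
\end{proof}

\begin{corollary}\label{cor:H3}
Assumption \eqref{eq:H1} implies \eqref{eq:H3} with a universal constant $C_1$.
\end{corollary}

\begin{proof}
Let $x\in S_3(v,t)$ and $|z|\le t/(2R)$. Applying \eqref{eq:H1} to the vectors $v\mp z/t$, we get
\[
u(x+z)\ge u(x+tv)-t\ge u(x)-4t,\qquad u(x+tv+z)\le u(x)+t\le u(x+tv)+4t.
\]
By the Harnack inequality in \eqref{eq:KS}, the oscillation of $u$ is at most $Ct$ in each of the balls of radius $t/(4R)$ about $x$ and $x+tv$. Now apply Theorem \ref{thm:lip} in these balls.
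\end{proof}

\section{H\"older estimates for the gradient}\label{sec:holder}

By Corollary \ref{cor:H3}, the constants in Lemma \ref{lem:segment} are universal. The bound \eqref{eq:H3} alone lets us move the segment sideways by a distance of order $h/R$. The next lemma improves this by a power of $R$. Let $\kappa=1/(b+3)$.

\begin{lemma}[Wide strips]\label{lem:strip}
Let $u$ be a regular solution in $B_4$ satisfying \eqref{eq:H1} and \eqref{eq:H2}, and let $h,\mu,\lambda,v$ be given by Lemma \ref{lem:segment}. Then for every $e'\in\mathbb S^{n-1}$ there is a point $x$ such that
\[
x+ze'\in S_3(v,h)\quad\text{for all }0\le z\le c\,\mu hR^{\kappa-1}.
\]
\end{lemma}

\begin{proof}
Let $J=\lfloor R^\kappa\rfloor$ and $d=c_1\mu h/R$, where $c_1\le1/6$ will be fixed at the end. The constants $C$ below do not depend on $c_1$. Note that $Jd\le\mu$, and that $v+\zeta e'/h\in\V_{\lambda+\mu}$ for $\zeta\in[-d,d]$. For such $\zeta$, define
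\[
g(x,\zeta)=\E\big(\nabla u(x),\nabla u(x+hv+\zeta e')\big)\quad\text{if }x\in S_{\lambda+3\mu}(v+\zeta e'/h,h),
\]
and $g(x,\zeta)=0$ for all other $x\in\R^n$. By \eqref{eq:energy}, $\int_{\R^n} g(x,\zeta)\,dx\le CY(\lambda+4\mu)$.

Given $x$ and $z\in[0,Jd]$, we consider for $m=2J$ and for $m=2J+1$ the zigzag
\[
x_i=\begin{cases}x+\frac{iz}{m}e',& i\text{ even},\\[2pt] x+\frac{iz}me'+hv,& i\text{ odd},\end{cases}\qquad i=0,\dots,m.
\]
The first zigzag joins $x$ to $x+ze'$, and the second joins $x$ to $x+ze'+hv$. Each link joins a point $x_j$ with $j$ even to $x_j+hv\pm\frac zme'$, and we assign to it the number $g(x_j,\pm z/m)$. Let $\Gamma(x,z)$ be the sum of these $4J+1$ numbers. For fixed $z$, each of them is a translate of some $g(\cdot,\zeta)$, so $\int_{\R^n}\Gamma(x,z)\,dx\le CJY(\lambda+4\mu)$. We integrate in $z$ and use \eqref{eq:doubling} to find a point $x\in S_{\lambda+\mu}(v,h)$ such that
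\begin{equation}\label{eq:goodpoint}
\int_0^{Jd}\Gamma(x,z)\,dz\le CJ^2d\,\omega(p),\qquad\text{where }p=\nabla u(x).
\end{equation}
By \eqref{eq:H3}, $|p|\le CR$.

Let $Z$ be the supremum of the numbers $Z'\le Jd$ such that
\begin{equation}\label{eq:cont}
u(x+z'e'+hv)-u(x+ze')>-(\lambda+3\mu)h\quad\text{for all }z,z'\in[0,Z']\text{ with }|z-z'|\le d.
\end{equation}
By continuity $Z>0$. If $z<Z$, then the number assigned to each link equals the value of $\E$ at the gradients at its two ends. Hence \eqref{eq:w3}, together with \eqref{eq:w2} for $\theta=1$, gives
\[
|\nabla u(x+ze')-p|+|\nabla u(x+ze'+hv)-p|\le2+CJ^{b+1}\frac{\Gamma(x,z)}{\omega(p)}.
\]
By \eqref{eq:goodpoint}, the integral of the left hand side over $[0,Z]$ is at most $CJ^{b+3}d\le CRd$. Therefore, for $z,z'\in[0,Z]$ with $|z-z'|\le d$,
\begin{align*}
u(x+z'e'+hv)-u(x+ze')&\ge u(x+hv)-u(x)+(z'-z)\,p\cdot e'-CRd\\
&\ge-(\lambda+\mu)h-Cc_1\mu h.
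\end{align*}
We fix $c_1$ so that $Cc_1\le1$. Then \eqref{eq:cont} holds on $[0,Z]$ with a margin of $\mu h$, and by continuity $Z=Jd$. Since $Jd\ge\frac12c_1\mu hR^{\kappa-1}$, the lemma follows.
\end{proof}

We now apply this to the caps of a convex set that contains the gradient. For a compact convex set $K$, we denote its support function and its caps by
\[
\sigma_K(\xi)=\max_{p\in K}p\cdot\xi,\qquad K(e,s)=\{p\in K:p\cdot e\ge\sigma_K(e)-s\}.
\]
We also let
\[
N(e,s)=\{\zeta\in\overline B_1:|\zeta\cdot(p-q)|\le s\ \text{ for all }p,q\in K(e,s)\}.
\]
This symmetric convex body describes how far $e$ can be tilted while remaining an approximate normal of the cap.

Given $e\in\mathbb S^{n-1}$, we can subtract a linear function from $u$, and translate $K$ accordingly, so that
\begin{equation}\label{eq:norm}
0\in K\quad\text{and}\quad\sigma_K(e)=0.\qquad\text{We then set }R=\max\Big(1,\max_{p\in K(e,1)}|p|\Big).
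\end{equation}
Let
\[
N=\{\zeta\in\overline B_1:|\zeta\cdot p|\le1\ \text{ for all }p\in K(e,1)\}.
\]
This body contains $\overline B_{1/R}$, and it contains $s^{-1}N(e,s)$ for $s\ge1$. If $p\in K$, then $p/\max(1,-p\cdot e)\in K(e,1)$ by convexity. Hence
\begin{equation}\label{eq:tilt}
|\zeta\cdot p|\le\max(1,-p\cdot e)\quad\text{and}\quad p\cdot(e+\zeta)\le1\qquad\text{for all }p\in K,\ \zeta\in N.
\end{equation}
In particular, the inequality in \eqref{eq:H1} holds wherever $\nabla u\in K$.

\begin{lemma}\label{lem:mass}
Let $u$ be a regular solution with $\nabla u\in K$ in $B_4$. Assume \eqref{eq:norm} and \eqref{eq:H2}. Then
\[
|\{x\in B_4:\nabla u(x)\in K(e,46)\}|\ge cR^{\kappa/2}\,|N(e,46)|.
\]
\end{lemma}

\begin{proof}
Let $U$ be the set on the left hand side. There is a unit vector $e'$ such that $|\zeta\cdot e'|\le1/R$ on $N$. Indeed, if $R>1$ we take the direction of a longest vector in $K(e,1)$, and if $R=1$ any $e'$ works. Apply Lemma \ref{lem:strip} with this $e'$. We obtain points $x_i=x+i(h/R)e'\in S_3(v,h)$, $0\le i<m$, where $m\ge c\mu R^\kappa$.

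Fix $i$ and $\zeta\in\frac16N$, and let $y(t)=x_i+thv+h\zeta$ for $\frac13\le t\le\frac23$. Since $v-e\in\frac12N$, we have $v\pm3\zeta\in e+N$. So \eqref{eq:tilt} gives
\[
u(y(\tfrac13))\le u(x_i)+\tfrac h3,\qquad u(x_i+hv)\le u(y(\tfrac23))+\tfrac h3,
\]
and therefore $u(y(\frac23))-u(y(\frac13))\ge-11h/3$. This means that the nonnegative function $1-\nabla u(y(t))\cdot v$ has average at most $12$ on $[\frac13,\frac23]$. On at least half of this interval we thus have, by \eqref{eq:tilt},
\[
-23\le\nabla u\cdot v\le\nabla u\cdot e+\tfrac12\max(1,-\nabla u\cdot e)\quad\text{at }y(t),
\]
which implies $y(t)\in U$.

Averaging over $i$ and $\zeta$, we find a value of $t$ for which
\[
\sum_{i=0}^{m-1}\big|U\cap(x_i+thv+\tfrac h6N)\big|\ge\frac m2\,\big|\tfrac h6N\big|.
\]
These translates of $\frac h6N$ are disjoint by the choice of $e'$. Since $\mu\ge h\ge c(\log2R)^{-C}$, we conclude that
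\[
|U|\ge c\mu h^nR^\kappa|N|\ge cR^{\kappa/2}|N(e,46)|.\qedhere
\]
\end{proof}

The opposite inequality, without the factor $R^{\kappa/2}$, always holds in some direction. This is a fact about convex sets, and its proof is given in the appendix.

\begin{lemma}[Selection of a direction]\label{lem:select}
Let $K\subset\R^n$ be compact and convex, let $\nu$ be a finite Borel measure on $K$, and let $s>0$. Then there exists $e\in\mathbb S^{n-1}$ such that
\[
\nu(K(e,s))\le C(n)\,\nu(K)\,|N(e,s)|.
\]
\end{lemma}

We can now prove the alternative described in the introduction. Its constants do not depend on the size of $K$.

\begin{lemma}\label{lem:alt}
There exist universal constants $L\ge4$ and $M$ with the following property. Let $u$ be a regular solution in $B_L$ whose gradient takes values in a compact convex set $K$. Then at least one of the following holds:
\begin{enumerate}
\item[(i)] there is $e\in\mathbb S^{n-1}$ such that $\nabla u\cdot e\le\sigma_K(e)-1$ in $B_1$;
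\item[(ii)] there is $q\in\R^n$ such that $|\nabla u-q|\le M$ in $B_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (i) fails. Let $\nu$ be the image under $\nabla u$ of Lebesgue measure on $B_4$, and let $e$ be given by Lemma \ref{lem:select} with $s=46$. We normalize as in \eqref{eq:norm}. Then \eqref{eq:H2} holds, and Lemma \ref{lem:mass} gives
\[
cR^{\kappa/2}|N(e,46)|\le\nu(K(e,46))\le C|N(e,46)|.
\]
Hence $R\le R_0$ for a universal $R_0\ge2$, which does not depend on $L$. We fix $T=20R_0$ and $L=4+2T$.

By Lemma \ref{lem:segment}, there are $h\in[c,1/4]$, $v\in\V_3$ and $x\in B_3$ such that $u(x+hv)>u(x)-3h$. Consider the cone
\[
\Sigma=\{tv':t>0,\ |v'-v|<1/(2R_0)\}.
\]
The vectors $v'$ here satisfy $|v'-e|\le1/R$ and $|v'|\ge1/4$. So by \eqref{eq:tilt},
\begin{equation}\label{eq:cone}
u(y')-u(y)\le4|y'-y|\le8L\quad\text{if }y,y'\in B_L\text{ and }y'-y\in\Sigma.
\end{equation}
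Thus $u-u(x+hv)+8L$ is nonnegative in $B_L\cap(x+hv-\Sigma)$, and its value at $x$ is at most $8L+1$. This domain contains the balls of radius $h/(2R_0)$ centered on the segment from $x$ to $\bar x=x-Tv$. A universal number of applications of the Harnack inequality gives $u(\bar x)\le u(x+hv)+C\le u(x)+C$.

Since $B_4\subset B_{10}(x)\subset\bar x+\Sigma$, a second use of \eqref{eq:cone} shows that $u\le u(x)+C$ in $B_4$. The Harnack inequality for $u(x)+C-u$ gives $\osc_{B_3}u\le C$. By Theorem \ref{thm:lip}, $|\nabla u|\le C$ in $B_1$. Undoing the normalization, we obtain (ii).
\end{proof}

\begin{theorem}\label{thm:apriori}
There is a universal $\alpha\in(0,1)$ such that every regular solution in $B_1$ satisfies
\[
\|\nabla u\|_{C^\alpha(B_{1/2})}\le C\|u\|_{L^1(B_1)}.
\]
\end{theorem}

\begin{proof}
By \eqref{eq:KS}, Theorem \ref{thm:lip} and a covering argument, $|\nabla u|\le C\|u\|_{L^1(B_1)}$ in $B_{5/8}$. Fix $x_0\in B_{1/2}$. For $r\le1/8$, let $K_r$ be the closed convex hull of $\nabla u(B_r(x_0))$, and let
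\[
W(r)=\int_{\mathbb S^{n-1}}\sigma_{K_r}.
\]
This is a multiple of the mean width of $K_r$, so it is comparable to $\diam K_r$.

Suppose that $\diam K_r>0$. We rescale $B_r(x_0)$ to $B_L$, and multiply $u$ by a constant so that the diameter of $K_r$ becomes $2M+2$. Then we apply Lemma \ref{lem:alt}. With this normalization (ii) implies (i), for one of the two unit vectors parallel to a diameter of $K_r$. Scaling back, we find $e\in\mathbb S^{n-1}$ with
\[
\sigma_{K_r}(e)-\sigma_{K_{r/L}}(e)\ge\frac{\diam K_r}{2M+2}.
\]
The function $\sigma_{K_r}-\sigma_{K_{r/L}}$ is nonnegative, and it is Lipschitz with constant $2\diam K_r$. Integrating it over the sphere, we get
\[
W(r/L)\le W(r)-c\diam K_r\le(1-c')W(r)
\]
for a universal $c'\in(0,1/2)$. This also holds if $\diam K_r=0$. By iteration, $\diam K_r\le Cr^\alpha\diam K_{1/8}$, where $L^{-\alpha}=1-c'$. The theorem follows.
\end{proof}

\section{Approximation}\label{sec:approx}

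We return to a general continuous nonconstant field $A$ satisfying \eqref{eq:mono}. Subtracting a constant, we may assume that $A(0)=0$.

\begin{lemma}\label{lem:dirichlet}
Let $B$ be a ball and $\varphi\in C^\infty(\overline B)$. There is a Lipschitz weak solution $v$ of \eqref{eq:main} in $B$, with $v=\varphi$ on $\partial B$, which is a uniform limit of regular solutions. In particular, the scaled versions of Theorem \ref{thm:apriori} hold for $v$.
\end{lemma}

\begin{proof}
Let $A_j$ be the convolution of $A$ with a standard nonnegative mollifier at scale $1/j$. By the triangle inequality, $A_j$ satisfies \eqref{eq:mono}. Since $A$ is injective, it is strictly monotone. So $\diver A$ is a nonnegative measure that charges every nonempty open set. Hence $\diver A_j>0$, and $DA_j\ne0$ everywhere.

Smooth boundary data on a ball satisfy the bounded slope condition. By \cite[Section 11.3]{GT}, the elliptic equation $\diver A_j(\nabla v_j)=0$ therefore has a solution $v_j\in C^2(\overline B)$ with $v_j=\varphi$ on $\partial B$, and $\sup_B|\nabla v_j|$ is bounded in terms of $B$ and $\varphi$ alone. By Theorem \ref{thm:apriori}, a subsequence converges uniformly in $\overline B$ and in $C^1_{loc}(B)$. Its limit is the desired solution.
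\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G(t)=\int_0^t\max_{|q|\le\tau}|A(q)|\,d\tau$. This function is convex and increasing. By \eqref{eq:qs} and \eqref{eq:w3},
\begin{equation}\label{eq:G}
cG(|p|)\le\E(p,0)\le CG(|p|),\qquad \E(p,q)\le C\big(G(|p|)+G(|q|)\big).
\end{equation}
In particular $G(|\nabla u|)\in L^1_{loc}(B_1)$.

Let $B\Subset B_1$ be a ball, and let $u_k$ be mollifications of $u$. Then $\nabla u_k\to\nabla u$ a.e. By Jensen's inequality, $G(|\nabla u_k|)$ is bounded by the mollification of $G(|\nabla u|)$, so it is equi-integrable in $B$. It follows from \eqref{eq:G} that $\int_B\E(\nabla u_k,\nabla u)\to0$.

Let $v_k$ be given by Lemma \ref{lem:dirichlet} with $\varphi=u_k$. The function $v_k-u_k$ is Lipschitz and vanishes on $\partial B$. Since $A(\nabla u)\in L^1_{loc}(B_1)$, it is an admissible test function for the equations of both $u$ and $v_k$. This gives
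\[
\delta\int_B\E(\nabla v_k,\nabla u)\le\int_B|A(\nabla v_k)-A(\nabla u)|\,|\nabla u_k-\nabla u|,
\]
and the left hand side is finite by \eqref{eq:G}. The contribution of the set where $|\nabla u_k-\nabla u|\le\frac\delta2|\nabla v_k-\nabla u|$ can be absorbed on the left. Elsewhere, \eqref{eq:qs} gives $|A(\nabla v_k)-A(\nabla u)|\le C|A(\nabla u_k)-A(\nabla u)|$. Therefore
\[
\int_B\E(\nabla v_k,\nabla u)\le C\int_B\E(\nabla u_k,\nabla u)\to0.
\]
By \eqref{eq:w2}, $\nabla v_k\to\nabla u$ a.e. along a subsequence. By \eqref{eq:w3} and \eqref{eq:G}, the functions $G(|\nabla v_k|)$ are equi-integrable, and hence so are the $|\nabla v_k|$. Using the Poincar\'e inequality for $v_k-u_k$, we conclude that $v_k\to u$ in $W^{1,1}(B)$ along this subsequence. The interior estimates for $v_k$ now pass to the limit, and a covering argument finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:min}]
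Subtracting an affine function, we may assume that $F(0)=0$ and $\nabla F(0)=0$. The inequality $D^2F\,\xi\cdot\xi\ge H^{-1}|D^2F\,\xi||\xi|$ is preserved by mollification. Integrating it along segments and passing to the limit, we see that $A=\nabla F$ satisfies \eqref{eq:mono} with $\delta=1/H$. By \eqref{eq:mono} and \eqref{eq:qs}, $F(p)=\int_0^1A(tp)\cdot p\,dt$ is comparable to $G(|p|)$, and $|A(q)|\le C(F)(1+F(p))$ for $|q-p|\le1$. So $|A(\nabla u)||\nabla u|\in L^1_{loc}$, and $u$ solves \eqref{eq:main} by dominated convergence. Theorem \ref{thm:main} applies.
\end{proof}

\appendix
\section{Appendix}

We prove Lemma \ref{lem:select}. Here $c$ and $C$ depend only on $n$. After dilating $K$, we may assume that $s=1$. For $p\in K$, let
\[
g_p(\xi)=\sigma_K(\xi)-p\cdot\xi,\qquad G_p=\{\xi\in\overline B_1:g_p(\xi)\le1\}.
\]
The function $g_p$ is nonnegative, convex and positively homogeneous of degree one. Thus $G_p$ is a convex body, and it contains a ball whose radius does not depend on $p$. Writing $\hat\xi=\xi/|\xi|$, we have
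\begin{equation}\label{eq:incidence}
\xi\in G_p\quad\text{whenever }\xi\in B_1\setminus\{0\}\text{ and }p\in K(\hat\xi,1).
\end{equation}

\begin{lemma}\label{lem:typical}
There is a measurable set $\Xi\subset B_1\setminus\{0\}$ with $|\Xi|\ge|B_1|/2$ such that
\[
|G_p|\le C|N(\hat\xi,1)|\quad\text{for all }\xi\in\Xi\text{ and }p\in K(\hat\xi,1).
\]
\end{lemma}

\begin{proof}
By John's theorem, there are points $z_p$ and ellipsoids $E_p$ centered at the origin such that
\[
z_p+E_p\subset G_p\subset z_p+nE_p.
\]
Choose a maximal family $p_1,\dots,p_m\in K$ for which the sets $z_{p_j}+\frac12E_{p_j}$ are pairwise disjoint. The family is finite, because these sets lie in $\overline B_1$ and their volumes are bounded below. Let $k=4n+4$ and $W_j=kG_{p_j}$, the dilation being about the origin. Then $\sum_j|W_j|\le C$.

We claim that every $G_p$ is contained in some $W_j$. By maximality, $z_p+\frac12E_p$ meets some $z_{p_j}+\frac12E_{p_j}$ at a point $z$. If $\xi\in G_p$, then $\xi-z\in(n+\frac12)E_p$, and so
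\[
\xi'=z-\frac{\xi-z}{2n+1}\in z_p+E_p\subset G_p.
\]
The function $\ell=g_{p_j}-g_p$ is linear, with $\ell(z)\le1$ and $\ell(\xi')\ge-1$. Hence
\[
\ell(\xi)=(2n+2)\ell(z)-(2n+1)\ell(\xi')\le4n+3.
\]
Thus $g_{p_j}(\xi)\le k$, which gives $\xi\in W_j$ and proves the claim.

Let $W_j'$ be the image of $W_j$ under the homothety with center $kz_{p_j}$ and ratio $1-\theta$. By convexity,
\[
W_j'+\theta kE_{p_j}\subset W_j\qquad\text{and}\qquad|W_j\setminus W_j'|\le n\theta|W_j|.
\]
We fix $\theta=\theta(n)\in(0,1)$ so that $\sum_j|W_j\setminus W'_j|\le|B_1|/2$. Let $\Xi$ be the set of nonzero points of $B_1$ that belong to none of the sets $W_j\setminus W_j'$.

Let $\xi\in\Xi$ and $p\in K(\hat\xi,1)$, and choose $j$ with $G_p\subset W_j$. By \eqref{eq:incidence}, $\xi\in W_j$, and therefore $\xi\in W'_j$. For any $q\in K(\hat\xi,1)$, the linear function
\[
\eta\mapsto(q-p_j)\cdot\eta=g_{p_j}(\eta)-g_q(\eta)
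\]
is at most $k$ on $W_j$ and at least $-1$ at $\xi$. If $\zeta\in\theta kE_{p_j}$, then $\xi\pm\zeta\in W_j$, and so $|(q-p_j)\cdot\zeta|\le k+1$. Since also $E_{p_j}\subset\overline B_1$, it follows that
\[
\frac{\theta k}{2(k+1)}E_{p_j}\subset N(\hat\xi,1).
\]
Hence $|N(\hat\xi,1)|\ge c|W_j|\ge c|G_p|$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:select}]
By Lemma \ref{lem:typical}, \eqref{eq:incidence} and Fubini's theorem,
\[
\int_\Xi\frac{\nu(K(\hat\xi,1))}{|N(\hat\xi,1)|}\,d\xi\le C\int_K\int_{G_p}\frac{d\xi}{|G_p|}\,d\nu(p)=C\nu(K).
\]
Since $|\Xi|\ge|B_1|/2$, some $e=\hat\xi$ with $\xi\in\Xi$ has the required property.
\end{proof}

\end{document}
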